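\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gen}{\mathsf{g}}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Complete Einstein almost K\"ahler manifolds\\ in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

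\maketitle

\begin{abstract}
We show that the analogue of the Goldberg conjecture for complete manifolds is false in dimension four. More generally, for every $n\geq2$ we construct an explicit infinite-dimensional family of complete Einstein almost K\"ahler structures on $\R^{2n}$ with negative sectional curvature and holonomy $\SO(2n)$. For $n=2$ the metrics are self-dual, and we obtain further complete examples on plane bundles over closed surfaces. The construction also gives local non-K\"ahler examples in dimension four with any non-zero scalar curvature.
\end{abstract}

\section{Introduction}
An \emph{almost K\"ahler structure} $(g,J,\Omega)$ on a manifold of dimension $2n$ consists of a Riemannian metric $g$ and an orthogonal almost complex structure $J$ such that the form $\Omega=g(J\cdot,\cdot)$ is closed. It is \emph{K\"ahler} if $\Omega$ is parallel, or equivalently if $J$ is integrable, and \emph{strictly almost K\"ahler} otherwise.

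Goldberg \cite{Goldberg} conjectured that a compact Einstein manifold cannot be strictly almost K\"ahler. Sekigawa \cite{Sekigawa} proved this when the scalar curvature $s$ is non-negative, and there are recent non-compact versions of his theorem for ALE four-manifolds \cite{Ghosh} and for gradient shrinking Ricci solitons \cite{Xie}. The case $s<0$ is open, even in dimension four. Conti and Fern\'andez \cite{CF} bounded the mean $*$-scalar curvature of a possible counterexample, and studied the corresponding problem for almost cok\"ahler manifolds.

In higher dimensions, it is known that compactness cannot be weakened to completeness. The first examples are due to Alekseevsky (see \cite[14.100]{Besse}). Apostolov, Dr\u{a}ghici and Moroianu \cite{ADM} found examples in every even dimension greater than four, and \cite{CF} contains an almost cok\"ahler example of dimension five. All of these are homogeneous.

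In dimension four, even local examples are scarce, because the equations are overdetermined (see \cite{AD} for a survey). The first one was found by Nurowski and Przanowski \cite{NP}. It belongs to a family due to Tod, which was characterized by Armstrong \cite{Armstrong}; a second family appears in \cite{ACG}. These metrics are Ricci-flat and incomplete. As far as we know, no other four-dimensional examples have been found, so that the following questions have remained open:

\medskip
{\em Is every complete Einstein almost K\"ahler four-manifold K\"ahler? Is this true locally when the scalar curvature is not zero?}

\medskip

A positive answer to either question would prove the Goldberg conjecture in dimension four. In this paper we show that both answers are negative. The simplest of our examples is
\begin{equation}
\label{eqn:example}
\tfrac12g=(dr-\tanh r\,\sigma_1)^2+\sinh^2r\cosh^2r\,(\sigma_2+\sigma_3)^2+\tfrac34\cosh^2r\,(\sigma_1^2+\sigma_2^2),
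\end{equation}
where the $\sigma_i$ are left-invariant forms on $\mathrm{SL}(2,\R)$ with
\[d\sigma_1=2\sigma_2\wedge\sigma_3,\quad d\sigma_2=2\sigma_3\wedge\sigma_1,\quad d\sigma_3=-\tfrac12\sigma_1\wedge\sigma_2 .\]
This metric extends across $r=0$ to a complete, self-dual, Einstein, strictly almost K\"ahler metric on $\R^4$.

The idea of the construction is to regard complex hyperbolic space as a symplectic vector space, by means of global Darboux coordinates (cf.\ \cite{McDuff}). It can then be used as the fibre of a vector bundle over a Riemann surface, with a linear connection that preserves the symplectic form of the fibres, but not their metric. The total space carries an almost K\"ahler structure, defined as in Sternberg's minimal coupling \cite{Sternberg} and Calabi's ansatz \cite{Calabi79}. We prove that it is Einstein if the data on the surface solve a system of Toda type, which is no longer overdetermined (Theorem~\ref{thm:einstein}). In dimension four the metric is self-dual, and for $s=0$ it reduces to Tod's. We note that in neutral signature, half conformally flat Einstein metrics with $s\neq0$ and a symplectic form were obtained from projective surfaces by Dunajski and Mettler \cite{DM}.

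For a line bundle and $s<0$, our system is the one satisfied by a projective special K\"ahler curve (see \cite{Freed}), and it can be solved in terms of one holomorphic function. This gives local examples with either sign of $s$ (Corollary~\ref{cor:local}), and leads to the main result (Theorem~\ref{thm:main}): \emph{for every $n\geq2$ there is an infinite-dimensional family of complete, Einstein, strictly almost K\"ahler structures on $\R^{2n}$ with negative sectional curvature and holonomy $\SO(2n)$.} Unlike the metrics of \cite{ADM}, these are not homogeneous, and they are not K\"ahler for any complex structure. We also construct complete examples, with $\nabla J$ square integrable, on the oriented plane bundle of Euler number $\ell$ over a closed surface of genus $\gen\geq2$, whenever $1-\gen<\ell\leq\gen-1$ (Theorem~\ref{thm:bundles}).

We do not settle the Goldberg conjecture itself, as our examples have no compact quotients. They do show that a proof has to use compactness in every dimension, even if one assumes that the curvature is negatively pinched and $\nabla J$ is uniformly small.

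\section{Almost Hermitian structures}\label{sec:preliminaries}

Throughout the paper $n=k+1\geq2$. The indices $p,q,r$ run from $0$ to $k$, the indices $i,j,l$ run from $1$ to $k$, and repeated indices are summed. We write $\ii=\sqrt{-1}$.

Let $(M,g,J,\Omega)$ be an almost Hermitian manifold of dimension $2n$. Let $\{\theta^p\}$ be a unitary coframe of $(1,0)$-forms with dual frame $\{e_p\}$, so that
\[g=2\sum\abs{\theta^p}^2,\qquad \Omega=\ii\,\theta^p\wedge\bar\theta^p .\]
The Levi-Civita connection $\nabla$ is given by the unique matrices of complex one-forms $\psi$ and $\beta$, respectively skew-Hermitian and skew-symmetric, such that
\begin{equation}
\label{eqn:structure}
d\theta^p=\psi^p_q\wedge\theta^q+\bar\beta_{pq}\wedge\bar\theta^q .
\end{equation}
Then $\nabla\Omega$ is the sum of $\ii\beta_{pq}\otimes\theta^p\wedge\theta^q$ and its conjugate. If $\Omega$ is closed, the $*$-scalar curvature is $s^*=s+\abs{\nabla\Omega}^2$ (see \cite{ADM}).

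The curvature $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ satisfies $R(\cdot,\cdot)e_q=-\Psi^p_q\,e_p-\Phi_{pq}\,\bar e_p$, where
\[
\Psi^p_q=d\psi^p_q-\psi^p_r\wedge\psi^r_q-\bar\beta_{pr}\wedge\beta_{rq},\qquad
\Phi_{pq}=d\beta_{pq}+\psi^r_p\wedge\beta_{rq}+\psi^r_q\wedge\beta_{pr}.
\]
We denote by $R_\eps$ the algebraic K\"ahler curvature tensor of constant holomorphic sectional curvature $-2\eps$ determined by $(g,J)$. It corresponds to $\Psi^p_q=\eps(\theta^p\wedge\bar\theta^q+\delta_{pq}\,\theta^r\wedge\bar\theta^r)$ and $\Phi=0$.

\begin{lemma}
\label{lemma:ricci}
Set $\kappa_q=\bar e_p\hook\Phi_{pq}$. Then
\begin{align*}
\ric(e_p,e_q)&=-\kappa_p(e_q)-\kappa_q(e_p),\\
\ric(e_p,\bar e_q)&=-(\Tr\Psi)(e_p,\bar e_q)-\kappa_p(\bar e_q)-\overline{\kappa_q(\bar e_p)}.
\end{align*}
\end{lemma}
\begin{proof}
Writing $R(X,Y,Z,W)=g(R(X,Y)Z,W)$, we have
\[\kappa_p(X)=-R(\bar e_r,X,e_p,e_r),\qquad \ric(e_p,X)=R(e_r,X,e_p,\bar e_r)-\kappa_p(X).\]
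The first formula follows from $R(e_r,e_q,e_p,\bar e_r)=R(\bar e_r,e_p,e_q,e_r)$, and the second from the Bianchi identity
\[R(e_r,\bar e_q,e_p,\bar e_r)=R(e_p,\bar e_q,e_r,\bar e_r)+R(e_r,e_p,\bar e_q,\bar e_r).\qedhere\]
\end{proof}

We shall need some formulae for complex space forms. Fix $\eps\in\R$. For a column vector $x\in\C^k$, set
\[z=1+\eps\abs{x}^2,\qquad F=\{x\in\C^k\mid z>0\},\qquad w=x/\sqrt z,\qquad c=\log z ;\]
thus, $z=(1-\eps\abs w^2)^{-1}$. We give $F$ the complex structure for which the $w^i$ are holomorphic coordinates, and the $\mathrm U(k)$-invariant K\"ahler metric
\[g_F=2h_{i\bar j}\,dw^id\bar w^j,\qquad h_{i\bar j}=z\delta_{ij}+\eps z^2\bar w^iw^j,\]
which has constant holomorphic sectional curvature $-2\eps$. Since $\det h=z^{k+1}$, there is a unitary coframe $\{\eta^i\}$ with $\eta^1\wedge\dots\wedge\eta^k=z^{(k+1)/2}dw^1\wedge\dots\wedge dw^k$. Let $\{e_i\}$ be the dual frame, and write $d\eta^i=\omega^i_j\wedge\eta^j$ with $\omega$ skew-Hermitian.

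Subscripts on a function, as in $u_i$, $u_{\bar i}$, $u_{ij\bar l}$, will denote successive covariant derivatives on $F$ in this frame. We also set
\[\partial_i=\frac{\partial}{\partial w^i},\qquad E=w^i\partial_i,\qquad \lambda_0=\tfrac12(\bar x^idx^i-x^id\bar x^i).\]

\begin{lemma}
\label{lemma:fibre}
For every function $u$ on $F$, the following hold:
\begin{gather}
\eta^i\wedge\bar\eta^i=dx^i\wedge d\bar x^i=-d\lambda_0,\quad (\partial-\bar\partial)c=2\eps\lambda_0,\quad \Tr\omega=-\eps(k+1)\lambda_0;\label{eqn:darboux}\\
c_{ij}=-c_ic_j,\quad c_{i\bar j}=\eps\delta_{ij},\quad c_{\bar i}e_i=\eps z^{-1}E,\quad c_ic_{\bar i}=\eps(1-z^{-1});\label{eqn:c}\\
(zu)_{ij}\,\eta^i\otimes\eta^j=z\,(\partial_i\partial_ju)\,dw^i\otimes dw^j;\label{eqn:hessian}\\
(zu)_{i\bar i}=\eps(k+1)zu+\partial_i\bar\partial_iu-\eps(E-1)(\bar E-1)u.\label{eqn:laplacian}
\end{gather}
Moreover, let $b$ be a symmetric complex matrix, $f=\frac12w^Tbw$ and $H=zf=\frac12x^Tbx$. Then
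\begin{gather}
H_{ij\bar l}=c_{\bar l}H_{ij},\quad H_{ijl}=-c_lH_{ij}-c_iH_{jl}-c_jH_{il},\quad H_{ij}c_{\bar j}=\eps f_i;\label{eqn:H}\\
\sum\abs{H_{ij}}^2=\abs b^2-2\eps\abs{bw}^2+\eps^2\abs{w^Tbw}^2,\qquad\text{where }\abs b^2=\Tr\bar bb.\label{eqn:normH}
\end{gather}
\end{lemma}
\begin{proof}
We have $\lambda_0=\frac z2(\bar w^idw^i-w^id\bar w^i)$ and $\partial_ic=\eps z\bar w^i$, which give the first two formulae in \eqref{eqn:darboux}. Differentiating $\eta^1\wedge\dots\wedge\eta^k$, we find $\Tr\omega=\frac{k+1}2(\bar\partial-\partial)c$, which gives the third.

In the coordinates $w^i$, the inverse metric and the Christoffel symbols are
\[h^{i\bar j}=z^{-1}(\delta_{ij}-\eps w^i\bar w^j),\qquad \Gamma^i_{jl}=\delta_{ij}\partial_lc+\delta_{il}\partial_jc.\]
Together with $\partial_i\partial_jc=\partial_ic\,\partial_jc$, $\partial_i\bar\partial_jc=\eps h_{i\bar j}$ and $Ez=z(z-1)$, they imply \eqref{eqn:c} and \eqref{eqn:hessian}. Formula \eqref{eqn:laplacian} follows from the Leibniz rule, because
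\[z_{i\bar i}=\eps\bigl((k+1)z-1\bigr),\quad z_{\bar i}u_i=\eps Eu,\quad zu_{i\bar i}=\partial_i\bar\partial_iu-\eps E\bar Eu .\]
By \eqref{eqn:hessian}, the $H_{ij}$ are the components of $z\,b_{ij}\,dw^i\otimes dw^j$. Differentiating and contracting this tensor, we obtain \eqref{eqn:H} and \eqref{eqn:normH}.
\end{proof}

\section{Einstein almost K\"ahler bundles}\label{sec:construction}
In this section we describe the construction. The arguments are local, and $\eps$ is an arbitrary real number.

Let $\Sigma$ be a connected Riemann surface with a conformal metric $g_\Sigma$. Locally, we write $g_\Sigma=2\abs\theta^2$ and $d\theta=\chi\wedge\theta$, where $\theta$ is a $(1,0)$-form and $\chi$ is imaginary; $e$ is the $(1,0)$-vector dual to $\theta$. Let $V\to\Sigma$ be a Hermitian vector bundle of rank $k$ with a unitary connection, and let $B$ be a $(1,0)$-form with values in $S^2V^*$. In a unitary frame of $V$, the connection is $d+a$ with $a$ skew-Hermitian, and $B=b\,\theta$ with $b$ symmetric. We say that $(\Sigma,V,B)$ is an \emph{$\eps$-triple} if
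\begin{equation}
\label{eqn:toda}
\begin{aligned}
dB-a^T\wedge B+B\wedge a&=0,\\
da+a\wedge a&=(\bar bb-\eps\,\id)\,\theta\wedge\bar\theta,\\
d\chi&=(2\eps-\abs b^2)\,\theta\wedge\bar\theta.
\end{aligned}
\end{equation}
The first equation says that $B$ is holomorphic, and the third that $g_\Sigma$ has Gauss curvature $\abs b^2-2\eps$. We denote by $b'$ the covariant derivative of $b$ along $e$, so that $db+\chi b-a^Tb-ba=b'\theta$.

Let $M\subset V$ be the open set where $z>0$. It is a bundle over $\Sigma$ with fibre $F$, and $M=V$ if $\eps\geq0$. The equation
\begin{equation}
\label{eqn:horizontal}
dx+ax-\bar B\bar x=0
\end{equation}
does not depend on the frame, and defines a horizontal distribution on $M$. The \emph{associated almost Hermitian structure} $(g,J,\Omega)$ is defined by declaring this distribution orthogonal to the fibres, and taking the K\"ahler structure of $F$ on the fibres and the lift of $(z\,g_\Sigma,J_\Sigma)$ on the horizontal spaces.

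In order to compute, we introduce the imaginary one-form
\[\HH=\bar x^Tax+\tfrac12\bigl(x^TBx-\bar x^T\bar B\bar x\bigr),\]
which we view as a form on $\Sigma$ with values in the functions on $F$. Equation \eqref{eqn:horizontal} reads $dx+\partial\HH/\partial\bar x=0$. By \eqref{eqn:darboux}, Hamiltonian vector fields and Poisson brackets have the same expression in the frames $\{\partial/\partial x^i\}$ and $\{e_i\}$. Hence the horizontal lift of a complex vector $X$ tangent to $\Sigma$ is
\begin{equation}
\label{eqn:lift}
X-U_{\bar l}\,e_l+U_l\,\bar e_l,\qquad U=\HH(X),
\end{equation}
and a unitary coframe on $M$ is given by
\[\theta^0=\sqrt z\,\theta,\qquad \theta^i=\eta^i+\HH_{\bar i},\qquad\text{with }\bar\theta^i=\bar\eta^i-\HH_i .\]
Let $d_\Sigma$ denote the exterior derivative at constant $x$. The first two equations in \eqref{eqn:toda} give
\begin{equation}
\label{eqn:curvature}
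\begin{aligned}
d_\Sigma\HH+\HH_j\wedge\HH_{\bar j}&=d_\Sigma\HH+(\bar x^Ta+x^TB)\wedge(ax-\bar B\bar x)\\
&=\bar x^T(da+a\wedge a)x-\abs{bx}^2\theta\wedge\bar\theta=(1-z)\,\theta\wedge\bar\theta .
\end{aligned}
\end{equation}
Since $\HH/z$ is a quadratic form in $(w,\bar w)$, we have $(E+\bar E)\HH=2z\HH$, that is,
\begin{equation}
\label{eqn:euler}
c_i\HH_{\bar i}+c_{\bar i}\HH_i=2\eps\HH .
\end{equation}
With $f$ and $H$ as in Lemma~\ref{lemma:fibre}, we set
\[\lambda=\lambda_0+\HH,\qquad\gamma=c_i\theta^i,\qquad \mu=\eps\,w^TBw=2\eps f\theta,\qquad T_{ij}=z^{-1/2}H_{ij},\]
and $\abs T^2=\sum\abs{T_{ij}}^2$. Notice that \eqref{eqn:hessian} implies $\HH_{ij}=T_{ij}\theta^0$, and that $T$ vanishes exactly over the zeros of $B$.

\begin{lemma}
\label{lemma:forms}
For every $\eps$-triple,
\begin{gather*}
dc=\gamma+\bar\gamma+\mu+\bar\mu,\qquad \gamma-\bar\gamma=2\eps\lambda,\qquad d\lambda=\theta\wedge\bar\theta-\theta^p\wedge\bar\theta^p,\\
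d\mu=2\eps f_i\,\theta^i\wedge\theta+(z\abs T^2-\abs b^2)\,\theta\wedge\bar\theta .
\end{gather*}
In particular, $\Omega=\ii\,\theta\wedge\bar\theta-\ii\,d\lambda$ is closed.
\end{lemma}
\begin{proof}
On horizontal vectors, \eqref{eqn:horizontal} gives $dz=\eps(x^TBx+\bar x^T\bar B\bar x)=z(\mu+\bar\mu)$; this proves the first formula. The second follows from \eqref{eqn:darboux} and \eqref{eqn:euler}. Expanding $\theta^i\wedge\bar\theta^i$, we find $d\lambda+\theta^i\wedge\bar\theta^i=d_\Sigma\HH+\HH_i\wedge\HH_{\bar i}$, so the third follows from \eqref{eqn:curvature}.

Since $f$ is holomorphic on the fibres, $d\mu-2\eps f_i\theta^i\wedge\theta$ is a multiple of $\theta\wedge\bar\theta$. By \eqref{eqn:toda}, $d(x^TBx)=2(dx+ax)^T\wedge Bx$. Therefore, on horizontal vectors,
\[d\mu=2\eps z^{-1}\bar x^T\bar B\wedge Bx-\bar\mu\wedge\mu=\bigl(-2\eps\abs{bw}^2+\eps^2\abs{w^Tbw}^2\bigr)\theta\wedge\bar\theta,\]
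and we conclude by \eqref{eqn:normH}.
\end{proof}

\begin{lemma}
\label{lemma:connection}
The Levi-Civita connection of $g$ is given by
\begin{gather*}
\psi^i_j=\omega^i_j-\HH_{\bar ij},\qquad \psi^0_i=-c_i\theta^0,\qquad\psi^i_0=c_{\bar i}\bar\theta^0,\qquad \psi^0_0=\chi-\eps\lambda-\tfrac12(\mu-\bar\mu),\\
\beta_{0i}=-\beta_{i0}=T_{ij}\theta^j,\qquad\beta_{ij}=0 .
\end{gather*}
In particular, $\abs{\nabla\Omega}^2=8\abs T^2$.
\end{lemma}
\begin{proof}
These matrices have the required symmetries, so it suffices to check \eqref{eqn:structure}. Using \eqref{eqn:curvature}, we compute
\begin{align*}
d\theta^i-\omega^i_j\wedge\theta^j&=\eta^j\wedge\HH_{\bar ij}+\bar\eta^j\wedge\HH_{\bar i\bar j}+d_\Sigma\HH_{\bar i}\\
&=\theta^j\wedge\HH_{\bar ij}+\bar\theta^j\wedge\HH_{\bar i\bar j}+(d_\Sigma\HH+\HH_j\wedge\HH_{\bar j})_{\bar i}\\
&=-\HH_{\bar ij}\wedge\theta^j-\bar T_{ij}\,\bar\theta^j\wedge\bar\theta^0+c_{\bar i}\,\bar\theta^0\wedge\theta^0 .
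\end{align*}
Lemma~\ref{lemma:forms} gives
\begin{equation}
\label{eqn:psi00}
\chi+\tfrac12dc=\psi^0_0+\gamma+\mu,
\end{equation}
so $d\theta^0=(\psi^0_0+\gamma)\wedge\theta^0=\psi^0_0\wedge\theta^0+\psi^0_i\wedge\theta^i$. The remaining term $\bar\beta_{0i}\wedge\bar\theta^i$ is zero, because $T$ is symmetric.
\end{proof}

\begin{lemma}
\label{lemma:DT}
The forms $DT_{ij}=dT_{ij}+\psi^0_0T_{ij}+\psi^l_iT_{lj}+\psi^l_jT_{il}$ satisfy
\[DT_{ij}=T_{ij}\bar\gamma-(2c_lT_{ij}+c_iT_{jl}+c_jT_{il})\theta^l+z^{-1}\bigl(H'_{ij}-2\eps zf_if_j-2\eps fH_{ij}\bigr)\theta^0,\]
where $H'=\frac12x^Tb'x$.
\end{lemma}
\begin{proof}
We may choose the frames so that $a$ and $\chi$ vanish at a given point of $\Sigma$, and compute over that point. By \eqref{eqn:psi00},
\[\sqrt z\,DT_{ij}=\bigl(dH_{ij}+\psi^l_iH_{lj}+\psi^l_jH_{il}\bigr)-(\gamma+\mu)H_{ij}.\]
On vertical vectors, the statement follows from \eqref{eqn:H}. On the horizontal vector \eqref{eqn:lift}, the first bracket equals $(XH)_{ij}+S_{ij}$, where
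\begin{align*}
S_{ij}&=-U_{\bar l}H_{ijl}+U_lH_{ij\bar l}-U_{\bar li}H_{lj}-U_{\bar lj}H_{il}\\
&=2\eps UH_{ij}-(U_{\bar li}-U_{\bar l}c_i)H_{lj}-(U_{\bar lj}-U_{\bar l}c_j)H_{il}
\end{align*}
by \eqref{eqn:H} and \eqref{eqn:euler}.

If $X=\bar e$, then $XH=0$ and $U=-z\bar f$. Thus $U_i=Uc_i$, whence
\begin{equation}
\label{eqn:U}
U_{\bar li}-U_{\bar l}c_i=\eps U\delta_{il}
\end{equation}
and $S_{ij}=0$. If $X=e$, then $XH=H'$ and $U=zf$. Thus $U_{\bar l}=Uc_{\bar l}$, whence $U_{\bar li}-U_{\bar l}c_i=\eps U\delta_{il}+zf_ic_{\bar l}$, and $S_{ij}=-2\eps zf_if_j$ by \eqref{eqn:H}. Since the lift of $e$ is $\sqrt z\,e_0$, the statement follows.
\end{proof}

\begin{theorem}
\label{thm:einstein}
The structure $(M,g,J,\Omega)$ associated to an $\eps$-triple is almost K\"ahler and Einstein, with
\[\ric=-\eps(n+1)g,\qquad s^*-s=8\abs T^2 .\]
It is K\"ahler if and only if $B=0$.
\end{theorem}
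\begin{proof}
Only the Ricci tensor remains to be computed. By Lemma~\ref{lemma:connection},
\begin{equation}
\label{eqn:Phi}
\begin{aligned}
\Phi_{ij}&=(c_jT_{il}-c_iT_{jl})\,\theta^0\wedge\theta^l,\\
\Phi_{0i}&=DT_{ij}\wedge\theta^j+T_{ij}c_{\bar j}\,\bar\theta^0\wedge\theta^0+T_{ij}\bar T_{jl}\,\bar\theta^0\wedge\bar\theta^l .
\end{aligned}
\end{equation}
By Lemma~\ref{lemma:DT}, the $(0,1)$-part of $DT_{ij}$ is $T_{ij}c_{\bar l}\bar\theta^l$. Therefore,
\[\kappa_i=T_{ij}c_{\bar j}\,\theta^0+T_{ij}\bar T_{jl}\,\bar\theta^l,\qquad \kappa_0=-T_{ij}c_{\bar j}\,\theta^i+\abs T^2\bar\theta^0 .\]
The matrix $\kappa_p(e_q)$ is skew-symmetric, so $\ric(e_p,e_q)=0$ by Lemma~\ref{lemma:ricci}. Since $\Tr\Psi=d\Tr\psi-2T_{ij}\bar T_{jl}\,\theta^i\wedge\bar\theta^l$, the same lemma gives
\begin{equation}
\label{eqn:ric11}
\ric(e_p,\bar e_q)\,\theta^p\wedge\bar\theta^q=-(d\Tr\psi)^{1,1}-2\abs T^2\theta^0\wedge\bar\theta^0 .
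\end{equation}

From \eqref{eqn:laplacian} we obtain $\HH_{\bar ii}=\eps(k+1)\HH+\Tr a+\frac12(\mu-\bar\mu)$. Hence, by \eqref{eqn:darboux} and Lemma~\ref{lemma:connection},
\[\Tr\psi=-\eps(k+2)\lambda+\chi-\Tr a-\mu+\bar\mu .\]
Equations \eqref{eqn:toda} give $d(\chi-\Tr a)=\bigl(\eps(k+2)-2\abs b^2\bigr)\theta\wedge\bar\theta$, and Lemma~\ref{lemma:forms} gives $d\lambda$ and $d\mu$. Adding up, the terms in $\abs b^2$ cancel, and
\begin{equation}
\label{eqn:chern}
(d\Tr\psi)^{1,1}=\eps(k+2)\,\theta^p\wedge\bar\theta^p-2\abs T^2\theta^0\wedge\bar\theta^0 .
\end{equation}
Substituting in \eqref{eqn:ric11}, we find $\ric(e_p,\bar e_q)=-\eps(k+2)\delta_{pq}$.
\end{proof}

Part of the curvature is not affected by $B$:
\begin{proposition}
\label{prop:selfdual}
For every $\eps$-triple, $\Psi^0_i=\eps\,\theta^0\wedge\bar\theta^i$. If $n=2$, then $g$ is self-dual for the orientation of $J$, and $\abs T^2=\abs b^2z^{-3}$.
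\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:connection}, $\Psi^0_i=\theta^0\wedge(dc_i+\psi^l_ic_l+c_i\gamma)$. By \eqref{eqn:c}, the form in brackets agrees with $\eps\bar\theta^i$ on vertical vectors. With the choices made in the proof of Lemma~\ref{lemma:DT}, its value on the lift of $\bar e$ is
\[-U_{\bar l}c_{il}+U_lc_{i\bar l}-U_{\bar li}c_l=\eps U_i-(U_{\bar li}-U_{\bar l}c_i)c_l,\]
which vanishes by \eqref{eqn:U}. This proves the first statement.

Let $n=2$. The tensor $R-R_\eps$ has zero Ricci contraction and $R_\eps$ is self-dual, so $R-R_\eps$ acts on $\Lambda^-$, the space of primitive $(1,1)$-forms, as the trace-free symmetric endomorphism $W^-$. By the first part, its kernel contains $\theta^0\wedge\bar\theta^1$ and $\theta^1\wedge\bar\theta^0$; hence $W^-=0$. The last formula is \eqref{eqn:normH}.
\end{proof}

\begin{remark}
For $\eps=0$, both the fibres and the connection \eqref{eqn:horizontal} are flat, and $\Phi^{1,1}=0$. In dimension four, these are the Ricci-flat examples of Nurowski, Przanowski and Tod (see \cite{AAD,Armstrong}).
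\end{remark}

\section{The complete case}\label{sec:complete}
In this section $\eps=1$, and $(g,J,\Omega)$ is the structure associated to a $1$-triple $(\Sigma,V,B)$. Thus $M=V$, and
\[z\geq1,\qquad \abs w<1,\qquad c_ic_{\bar i}<1,\qquad (h_{i\bar j})\geq z\,\id .\]

\begin{proposition}
\label{prop:complete}
If $g_\Sigma$ is complete, then so is $g$.
\end{proposition}
\begin{proof}
Since $z\geq1$, the projection to $\Sigma$ does not increase lengths. A curve of finite length in $M$ therefore lies over a compact set, on which $\abs b$ is bounded. By Lemma~\ref{lemma:forms}, $\abs{d\log z}\leq2+2\abs b$. It follows that $z$ is bounded along the curve, which is then contained in a compact set.
\end{proof}

Along each fibre, the curvature tends to that of complex hyperbolic space:
\begin{proposition}
\label{prop:estimate}
There is a constant $C$, depending only on $n$, such that
\[\abs{\nabla\Omega}+\abs{R-R_1}\leq C\bigl(\abs b+\abs b^2+\abs{b'}\bigr)z^{-1/2}.\]
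\end{proposition}
\begin{proof}
The inequality $(h_{i\bar j})\geq z\,\id$ and \eqref{eqn:hessian} give
\[\sum\abs{H_{ij}}^2\leq\abs b^2,\qquad \sum\abs{H'_{ij}}^2\leq\abs{b'}^2,\qquad z\sum\abs{f_i}^2\leq\abs b^2 .\]
Thus $T$ satisfies the estimate. So does $DT$, by Lemma~\ref{lemma:DT}, and hence $\Phi$, by \eqref{eqn:Phi}. By the symmetries of $R$, it remains to consider the components $\Psi^p_q(e_r,\bar e_{r'})$.

The components in which some index is zero are determined by $\Psi^0_i$ and $\Psi^0_0$. The former is given in Proposition~\ref{prop:selfdual}. For the latter, \eqref{eqn:toda} and Lemma~\ref{lemma:forms} give
\[(d\psi^0_0)^{1,1}=\theta^p\wedge\bar\theta^p+(z^{-1}-\abs T^2)\,\theta^0\wedge\bar\theta^0,\]
while $-\psi^0_i\wedge\psi^i_0=(1-z^{-1})\,\theta^0\wedge\bar\theta^0$. Therefore
\[(\Psi^0_0)^{1,1}=\theta^p\wedge\bar\theta^p+\theta^0\wedge\bar\theta^0+O(\abs T^2).\]
Finally, the restriction of $\Psi^i_j$ to a fibre differs from the curvature form of $F$ by $-\bar\beta_{i0}\wedge\beta_{0j}=O(\abs T^2)$.
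\end{proof}

\begin{corollary}
\label{cor:holonomy}
There is $\delta_n>0$ with the following property. If $b\neq0$ and $\abs b+\abs{b'}<\delta_n$ at some point of $\Sigma$, then $g$ has holonomy $\SO(2n)$ and is not locally homogeneous.
\end{corollary}
\begin{proof}
As an operator on $\Lambda^2=\mathfrak u(n)\oplus\mathfrak u(n)^\perp$, the tensor $R_1$ is invertible on the first summand and zero on the second. At the given point of the zero section we have $c_i=0$. Hence $\Phi^{1,1}=0$ by \eqref{eqn:Phi} and Lemma~\ref{lemma:DT}, which means that $R$ preserves both summands. It is invertible on the first if $\delta_n$ is small, and it is not zero on the second, because $\Phi_{0i}(\bar e_0,\bar e_i)=\abs b^2$. So $R$ has rank greater than $n^2$ at this point, and the holonomy algebra $\mathfrak h$ has dimension greater than $n^2$.

The algebraic curvature tensors whose image is contained in an $\mathrm O(2n)$-conjugate of $\mathfrak h$ form a closed set. Letting $z\to\infty$ along a fibre, we see from Proposition~\ref{prop:estimate} that $R_1$ belongs to this set. Thus a conjugate of $\mathfrak h$ contains $\mathfrak u(n)$ properly. Since $\mathfrak u(n)^\perp$ is an irreducible $\mathfrak u(n)$-module, $\mathfrak h=\mathfrak{so}(2n)$.

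If $g$ were locally homogeneous, the same limit would show that $R$ is conjugate to $R_1$ at every point, so that it would have rank $n^2$.
\end{proof}

In order to distinguish our examples, we recover the surface from the total space. By an \emph{isomorphism} we mean a diffeomorphism that preserves $g$ and $J$.
\begin{proposition}
\label{prop:isomorphism}
An isomorphism between the structures associated to two $1$-triples with $B\neq0$ preserves $z$, and covers a holomorphic isometry of the surfaces which preserves $\abs b$.
\end{proposition}
\begin{proof}
The form $d\Tr\psi$ and the function $\abs T^2$ depend only on $(g,J)$. By \eqref{eqn:chern}, an isomorphism preserves $\theta^0\wedge\bar\theta^0$ on the dense set where $T\neq0$, hence everywhere. So it maps fibres to fibres, covers a biholomorphism, and preserves the tensor $z\,g_\Sigma$. On each fibre the minimum of $z$ is $1$; it follows that $g_\Sigma$ and $z$ are preserved separately. Finally, $\abs T=\abs b$ where $z=1$.
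\end{proof}

\section{Einstein almost K\"ahler manifolds which are not K\"ahler}\label{sec:examples}
In this section we solve \eqref{eqn:toda}. The following formula is modelled on the description of projective special K\"ahler metrics by a prepotential (see \cite{Freed}).

\begin{lemma}
\label{lemma:explicit}
Let $\eps\neq0$, let $\varphi(\zeta)$ be a holomorphic function, and set
\[Y=1-\eps\abs\zeta^2+\eps\abs{\varphi'}^2-\eps^2\abs{\zeta\varphi'-2\varphi}^2,\qquad W=\eps^{-1}\bigl(\abs{Y_\zeta}^2-YY_{\zeta\bar\zeta}\bigr).\]
On any domain $\Sigma\subset\C$ where $Y$ and $W$ are positive, an $\eps$-triple with $V=\Sigma\times\C^k$ is defined by
\begin{gather*}
\theta=\frac{\sqrt W}Y\,d\zeta,\qquad B=\diag\Bigl(\frac{\varphi'''Y}W,0,\dots,0\Bigr)d\zeta,\\
a=\tfrac12(\bar\partial-\partial)\diag\Bigl(\log\frac YW,\log Y,\dots,\log Y\Bigr).
\end{gather*}
\end{lemma}
\begin{proof}
Let $\Delta_m$ be the determinant of the matrix $(\partial_\zeta^\alpha\partial_{\bar\zeta}^{\alpha'}Y)_{0\leq\alpha,\alpha'<m}$, so that $\Delta_1=Y$ and $\Delta_2=-\eps W$. The function $Y$ is the square norm of
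\[\Pi=(1,\zeta,\varphi',\zeta\varphi'-2\varphi)\]
for the Hermitian form $\diag(1,-\eps,\eps,-\eps^2)$. We have $\Pi''=\varphi'''\,(0,0,1,\zeta)$. Deleting in turn the fourth, third, second and first column of the matrix with rows $\Pi,\Pi',\Pi''$, we obtain as minors the four components of $\varphi'''\,\Pi$. The Cauchy--Binet formula then gives $\Delta_3=-\eps^2\abs{\varphi'''}^2Y$.

From the definition of $W$ and Jacobi's identity $\Delta_2^2\,(\log\abs{\Delta_2})_{\zeta\bar\zeta}=\Delta_1\Delta_3$, we obtain
\[\partial\bar\partial\log Y=-\eps\,\theta\wedge\bar\theta,\qquad \partial\bar\partial\log W=-\abs b^2\theta\wedge\bar\theta .\]
Since $\chi=\frac12(\bar\partial-\partial)\log(W/Y^2)$, these imply the last two equations in \eqref{eqn:toda}. The first one reduces to $dB_{11}=2a_{11}\wedge B_{11}$, which holds because $\varphi'''$ is holomorphic.
\end{proof}

For $\varphi=\zeta^3$ we have $Y=W=1$ at the origin. Theorem~\ref{thm:einstein} and Proposition~\ref{prop:selfdual} now answer the local question:
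\begin{corollary}
\label{cor:local}
Every non-zero real number is the scalar curvature of a self-dual, Einstein, strictly almost K\"ahler metric on an open subset of $\R^4$.
\end{corollary}

For $\eps=1$, the choice $\varphi=0$ gives complex hyperbolic space, and small functions $\varphi$ give complete deformations of it. Let $\mathcal X$ be the Banach space of bounded holomorphic functions on $\{\abs\zeta<2\}$ that vanish at the origin to order at least four.

\begin{theorem}
\label{thm:main}
For every $n\geq2$ and $\delta>0$ there is a family of strictly almost K\"ahler structures $(g,J,\Omega)$ on $\R^{2n}$, parametrized by a non-empty open set $\mathcal U\subset\mathcal X$, such that
\begin{enumerate}
\item[1)] $g$ is complete and $\ric=-(n+1)g$; if $n=2$, $g$ is self-dual;
\item[2)] the sectional curvature lies in $[-2-\delta,-\frac12+\delta]$, and $\abs{\nabla\Omega}\leq\delta$;
\item[3)] $g$ has holonomy $\SO(2n)$ and is not locally homogeneous;
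\item[4)] if $\varphi,\tilde\varphi\in\mathcal U$ determine isomorphic structures, then $\tilde\varphi(\alpha\zeta)=\alpha'\varphi(\zeta)$ for some constants $\alpha,\alpha'$ of modulus one.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathcal U$ be the set of those $\varphi\in\mathcal X$ such that $\Vert\varphi\Vert<\rho$ and $\varphi'''/\zeta$ has no zeros in the disc $D=\{\abs\zeta\leq\frac32\}$, where $\rho>0$ is small. This set is open, and it contains the small non-zero multiples of $\zeta^4$.

We apply Lemma~\ref{lemma:explicit} with $\eps=1$. As $\varphi\to0$, the functions $Y$ and $W$ tend to $1-\abs\zeta^2$ and $1$ on $D$, with all derivatives. So, for $\rho$ small, $\frac12\leq W\leq2$ on $D$, and
\[\Sigma=\{\zeta\in D\mid Y>0\}\]
is a smoothly bounded open disc with closure in the interior of $D$. Thus $M=\Sigma\times\C^k$ is diffeomorphic to $\R^{2n}$. The function $\log Y$ is proper on $\Sigma$, and its gradient is bounded for $g_\Sigma=2WY^{-2}\abs{d\zeta}^2$; hence $g_\Sigma$ is complete. Since $B\neq0$, the structure is strictly almost K\"ahler, and 1) follows from Theorem~\ref{thm:einstein} and Propositions~\ref{prop:selfdual} and~\ref{prop:complete}.

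The functions
\[\abs b=\abs{\varphi'''}Y^2W^{-3/2},\qquad \abs{b'}=WY^{-1}\abs{\partial_\zeta\bigl(\varphi'''Y^4W^{-3}\bigr)}\]
are bounded on $\Sigma$ by a constant multiple of $\rho$. The sectional curvature of $R_1$ lies in $[-2,-\frac12]$, so for $\rho$ small 2) and 3) follow from Proposition~\ref{prop:estimate} and Corollary~\ref{cor:holonomy}.

For 4) we argue as in \cite{Calabi53}. By Proposition~\ref{prop:isomorphism}, an isomorphism induces a holomorphic isometry $\sigma\colon\Sigma\to\tilde\Sigma$. It fixes the origin, which is the only zero of $B$ and of $\tilde B$. Since $\theta\wedge\bar\theta=-\partial\bar\partial\log Y$, the function $\log(\tilde Y\circ\sigma)-\log Y$ is harmonic. Its Taylor series at the origin has no purely holomorphic or antiholomorphic terms, so $\tilde Y\circ\sigma=Y$.

We expand this identity in powers of $\bar\zeta$. The coefficient of $\bar\zeta$ gives $\overline{\sigma'(0)}\,\sigma(\zeta)=\zeta$, so $\sigma(\zeta)=\alpha\zeta$ with $\abs\alpha=1$. Then $\tilde Y\circ\sigma$ is the function $Y$ attached to $\hat\varphi(\zeta)=\tilde\varphi(\alpha\zeta)$. The coefficient of $\bar\zeta^3$ in $Y$ is $4\bar\varphi_4\varphi'$, where $\varphi_4\neq0$ is the coefficient of $\zeta^4$ in $\varphi$. It follows that $\hat\varphi$ and $\varphi$ differ by a factor of modulus one.
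\end{proof}

We now turn to closed surfaces, where we solve \eqref{eqn:toda} as a system of equations of Kazdan--Warner type \cite{KW}.

\begin{theorem}
\label{thm:bundles}
Let $\Sigma$ be a closed Riemann surface of genus $\gen\geq2$, let $V$ be a holomorphic line bundle of degree $\ell>1-\gen$, and let $B$ be a non-zero holomorphic section of $K_\Sigma\otimes V^{-2}$. Then the total space of $V$ has a complete, self-dual, Einstein, strictly almost K\"ahler structure with bounded curvature, such that
\[\ric=-3g,\qquad\int_V\abs{\nabla\Omega}^2=64\pi^2(\gen-1+\ell).\]
The structure determines the pair $(\Sigma,\operatorname{div}B)$ up to biholomorphism.
\end{theorem}
\begin{proof}
Let $g_0=2\abs{\theta_0}^2$ be the conformal metric of curvature $-2$, which has area $2\pi(\gen-1)$. Let $h_0$ be a Hermitian metric on $V$ whose Chern connection has curvature $\nu\,\theta_0\wedge\bar\theta_0$, where $\nu=\ell/(\gen-1)>-1$. Denote by $Q$ the square norm of $B$ for these metrics.

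Take $g_\Sigma=e^ug_0$, and give $V$ the metric $e^{-v/2}h_0$ and its Chern connection. Then $\abs b^2=Qe^{v-u}$, the first equation in \eqref{eqn:toda} holds, and for $\eps=1$ the other two become
\[\nu+\tfrac14\Delta v=Qe^v-e^u,\qquad 2+\tfrac12\Delta u=2e^u-Qe^v,\]
where $\Delta=\operatorname{div}\operatorname{grad}$ refers to $g_0$. Equivalently,
\begin{equation}
\label{eqn:KW}
\tfrac14\Delta(2u+v)=e^u-(2+\nu),\qquad \tfrac12\Delta(u+v)=Qe^v-(2+2\nu).
\end{equation}
These are the Euler--Lagrange equations of the convex functional
\[\mathcal E(u,v)=\int_\Sigma\tfrac14\abs{du}^2+\tfrac14\abs{du+dv}^2+2\bigl(e^u-(2+\nu)u\bigr)+Qe^v-(2+2\nu)v ,\]
which is of class $C^1$ on $W^{1,2}\times W^{1,2}$ by Trudinger's inequality.

Let $u_0,v_0$ be the mean values of $u,v$. Since $\log Q$ is integrable, Jensen's inequality shows that the means of $e^u$ and $Qe^v$ are at least $e^{u_0}$ and $C'e^{v_0}$, for a constant $C'>0$. As $2+\nu$ and $2+2\nu$ are positive, a bound on $\mathcal E$ gives a bound on $u_0$, $v_0$ and the $L^2$ norms of $du$, $dv$. Thus $\mathcal E$ is coercive and has a minimum point, which is smooth by elliptic regularity. We obtain a $1$-triple, to which Theorem~\ref{thm:einstein} and Propositions~\ref{prop:selfdual}, \ref{prop:complete}, \ref{prop:estimate} and~\ref{prop:isomorphism} apply.

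Finally, $\abs{\nabla\Omega}^2=8\abs b^2z^{-3}$, and the volume form of $g$ is $z\,(\ii\,\theta\wedge\bar\theta)\wedge(\ii\,dx\wedge d\bar x)$. Integrating over the fibres and using \eqref{eqn:KW}, we find
\[\int_V\abs{\nabla\Omega}^2=16\pi\int_\Sigma Qe^v=32\pi^2(\gen-1)(2+2\nu)=64\pi^2(\gen-1+\ell).\qedhere\]
\end{proof}

For $1-\gen<\ell\leq\gen-1$, every effective divisor of degree $2(\gen-1-\ell)$ is the divisor of some $B$ as above. Hence the oriented plane bundle with Euler number $\ell$ carries a family of such structures that depends on $5\gen-5-2\ell$ complex parameters.

\begin{remark}
\label{remark:homogeneous}
Let $\Sigma$ be a complete surface of constant curvature $(2k-4)/(k+2)$, and let $V$ be the sum of $k$ copies of a square root of $K_\Sigma$. Then
\[a=\tfrac12\chi\,\id,\qquad b=\frac2{\sqrt{k+2}}\,\id\]
solve \eqref{eqn:toda} with $\eps=1$. For $k\geq3$, this gives complete examples on the bundle $\mathcal O(-1)^{\oplus k}$ over $\C P^1$.

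For $k=1$ and $\Sigma$ the hyperbolic plane, we obtain \eqref{eqn:example} by setting $x=e^{\ii t}\sinh r$, $\sigma_1+\ii\sigma_2=e^{2\ii t}B$ and $\ii\sigma_3=\ii\,dt+a$. This case can also be checked directly. In the coframe
\[\theta^0=\tfrac{\sqrt3}2\cosh r\,(\sigma_1+\ii\sigma_2),\qquad \theta^1=dr-\tanh r\,\sigma_1+\ii\sinh r\cosh r\,(\sigma_2+\sigma_3),\]
one finds $\beta_{01}=\frac2{\sqrt3}(\cosh r)^{-3}\theta^1$ and
\[\psi^0_1=-\tanh r\,\theta^0,\qquad\psi^0_0-\psi^1_1=\ii\bigl(2\sigma_3-\sigma_2+\cosh^2r\,(\sigma_2+\sigma_3)\bigr).\]
The curvature of $\Lambda^-$ is then given by $\Psi^0_1=\theta^0\wedge\bar\theta^1$ and $\Psi^0_0-\Psi^1_1=\theta^0\wedge\bar\theta^0-\theta^1\wedge\bar\theta^1$, which says that $g$ is self-dual and Einstein.
\end{remark}

\begin{remark}
By \cite[Theorem 4.3]{CF}, the mean value of $s^*$ on a compact, Einstein, strictly almost K\"ahler manifold is at most $s/5$. The metric \eqref{eqn:example} has $s^*=\bigl(1-\frac89(\cosh r)^{-6}\bigr)s$, which equals $s/9>s/5$ on the zero section. So this bound does not hold pointwise on complete manifolds.

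Moreover, the products of the manifolds of Theorem~\ref{thm:main}, suitably rescaled, with the five-dimensional group of \cite[Proposition 5.1]{CF} are complete Einstein almost cok\"ahler manifolds. They exist in every odd dimension greater than seven, their $*$-scalar curvature is not constant, and the leaves of their canonical foliation are not K\"ahler.
\end{remark}

\begin{remark}
By Proposition~\ref{prop:isomorphism}, the automorphisms of our complete examples preserve the unbounded function $z$. In particular, none of these structures descends to a compact quotient.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AAD} V.~Apostolov, J.~Armstrong and T.~Dr\u{a}ghici, Local models and integrability of certain almost K\"ahler 4-manifolds, \emph{Math. Ann.} \textbf{323} (2002), 633--666.

\bibitem{ACG} V.~Apostolov, D.~M.~J.~Calderbank and P.~Gauduchon, The geometry of weakly self-dual K\"ahler surfaces, \emph{Compositio Math.} \textbf{135} (2003), 279--322.

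\bibitem{AD} V.~Apostolov and T.~Dr\u{a}ghici, The curvature and the integrability of almost-K\"ahler manifolds: a survey, \emph{Fields Inst. Commun.} \textbf{35} (2003), 25--53.

\bibitem{ADM} V.~Apostolov, T.~Dr\u{a}ghici and A.~Moroianu, A splitting theorem for K\"ahler manifolds whose Ricci tensors have constant eigenvalues, \emph{Internat. J. Math.} \textbf{12} (2001), 769--789.

\bibitem{Armstrong} J.~Armstrong, An ansatz for almost-K\"ahler, Einstein 4-manifolds, \emph{J. Reine Angew. Math.} \textbf{542} (2002), 53--84.

\bibitem{Besse} A.~L.~Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Calabi53} E.~Calabi, Isometric imbedding of complex manifolds, \emph{Ann. of Math.} \textbf{58} (1953), 1--23.

\bibitem{Calabi79} E.~Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{12} (1979), 269--294.

\bibitem{CF} D.~Conti and M.~Fern\'andez, Einstein almost cok\"ahler manifolds, arXiv:1409.4437.

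\bibitem{DM} M.~Dunajski and T.~Mettler, Gauge theory on projective surfaces and anti-self-dual Einstein metrics in dimension four, arXiv:1509.04276.

\bibitem{Freed} D.~S.~Freed, Special K\"ahler manifolds, \emph{Comm. Math. Phys.} \textbf{203} (1999), 31--52.

\bibitem{Ghosh} P.~Ghosh, Mass and rigidity in almost K\"ahler geometry, arXiv:2603.08627.

\bibitem{Goldberg} S.~I.~Goldberg, Integrability of almost Kaehler manifolds, \emph{Proc. Amer. Math. Soc.} \textbf{21} (1969), 96--100.

\bibitem{KW} J.~L.~Kazdan and F.~W.~Warner, Curvature functions for compact 2-manifolds, \emph{Ann. of Math.} \textbf{99} (1974), 14--47.

\bibitem{McDuff} D.~McDuff, The symplectic structure of K\"ahler manifolds of nonpositive curvature, \emph{J. Differential Geom.} \textbf{28} (1988), 467--475.

\bibitem{NP} P.~Nurowski and M.~Przanowski, A four-dimensional example of a Ricci flat metric admitting almost-K\"ahler non-K\"ahler structure, \emph{Class. Quantum Grav.} \textbf{16} (1999), L9--L13.

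\bibitem{Sekigawa} K.~Sekigawa, On some compact Einstein almost K\"ahler manifolds, \emph{J. Math. Soc. Japan} \textbf{39} (1987), 677--684.

\bibitem{Sternberg} S.~Sternberg, Minimal coupling and the symplectic mechanics of a classical particle in the presence of a Yang--Mills field, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{74} (1977), 5253--5254.

\bibitem{Xie} J.~Xie, K\"ahlerity of complete almost-K\"ahler gradient shrinking Ricci solitons, arXiv:2609.00840.

\end{thebibliography}

\end{document}
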